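\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Primary decomposition and the average size of 2-Selmer groups in ADE families of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
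\maketitle

\begin{abstract}
Let $(G,V)$ be the Vinberg representation attached to a Dynkin diagram of type $A$, $D$ or $E$ and rank at least two. Laga \cite{laga} showed that the 2-Selmer groups of the Jacobians in the associated family of curves have average size at most $3\cdot 2^{m-1}$, where $m$ is the number of marked points. He conjectured a uniformity estimate, for the integral orbits whose discriminant is divisible by the square of a large prime, under which equality holds. We prove this estimate in every type, with the optimal order of magnitude. In particular, the average is exactly $3$ for plane quartics with a marked hyperflex, $6$ for plane quartics with a marked flex, and $3$ for trigonal curves of genus four with a marked triple ramification point. The proof rescales one primary component at each large prime and glues the resulting local orbits by means of totally isotropic subspaces in Galois cohomology.
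\end{abstract}

\noindent\textbf{Keywords:} Discriminant; Squarefree sieve; Selmer group; Totally isotropic; Vinberg representation.

\medskip
\noindent\textbf{Mathematics Subject Classification:} 11G30, 11N36, 11E72, 17B70

\section{Introduction}
Let $\hh$ be a split simple Lie algebra over $\Q$ of type $A$, $D$ or $E$, with rank $r\ge2$, root system $\Phi$ and adjoint group $H$. Let $\theta$ be the split stable involution of \cite{thorne13}; over $\mathbb{C}$ it is the Chevalley involution. The group $G=(H^\theta)^\circ$ acts on $V=\hh^{\theta=-1}$, and we put $d=\dim V$. In type $A$, the space $V$ consists of the traceless matrices that are symmetric with respect to a split form. The $H$-invariants of $\hh$, and also the $G$-invariants of $V$, are freely generated by homogeneous polynomials $f_1,\ldots,f_r$ whose degrees $d_i$ add up to $d$. They define a map
$$\chi=(f_1,\ldots,f_r)\colon\hh\to B=\mathbb{A}^r,$$
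which plays the role of the characteristic polynomial. We write $V_b=V\cap\chi^{-1}(b)$. The \emph{height} of $b$ is $\hgt(b)=\max_i|b_i|^{1/d_i}$. The \emph{discriminant} $\Delta$ is the invariant whose restriction to a Cartan subalgebra is a nonzero constant times $\prod_{\beta\in\Phi}\beta$. We regard $\hgt$ and $\Delta$ as functions on both $V$ and $B$, and we use the coordinates and integral models of \cite{laga}.

Thorne \cite{thorne13} attached to these data a family of curves $C_b$, $b\in B$, with $m\in\{1,2,3\}$ marked points at infinity (see Section 4). If $\Delta(b)\ne0$, then $C_b$ is smooth, and the 2-Selmer group of its Jacobian $J_b$ can be described by orbits of $G$ on $V_b$. A point $v\in V(\Q)$ is \emph{reducible} if $\Delta(v)=0$ or $v$ is $G(\Q)$-conjugate to a point of a Kostant section, and \emph{irreducible} otherwise.

\begin{definition}
Let $\Gamma=G(\Z)$. For a $\Gamma$-invariant set $E\subset V(\Z)$, let $N(E,X)$ be the number of irreducible $\Gamma$-orbits in $E$ of height less than $X$, each weighted by the reciprocal of the order of its stabilizer. For $M\ge 2$, let
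$$\cW_M=\{v\in V(\Z)\colon p^2\mid\Delta(v)\text{ for some prime }p>M\}.$$
\end{definition}

Orbit counting has been used to bound the average size of $\Sel_2J_b$ in one family after another \cite{bs,bg,sw,shankar,bh,lagaE6}. The following theorem covers all of them. In it, and in Corollary \ref{selmer}, $b$ runs over the points of $B(\Z)$ with $\Delta(b)\neq0$.

\begin{theorem}[{\cite[Theorem 1.3]{laga}}]\label{old}
When the points $b$ are ordered by height, the upper limit of the average of $|\Sel_2J_b|$ is at most $3\cdot2^{m-1}$.
\end{theorem}

The matching lower bound needs a squarefree sieve on $V$. Laga \cite{laga} reduced it to a \emph{uniformity estimate}, saying that the proportion of orbits lying in $\cW_M$ tends to zero as $M\to\infty$, which he stated as a conjecture. The estimate was proved in type $A_2$ by Bhargava and Shankar \cite{bs}, and Bhargava and Ho \cite{bh} found the exact averages in the other two families of genus one, of types $A_3$ and $D_4$. We know of no published proof in higher genus; the recent treatment of monic hyperelliptic curves in \cite{bsw26} again gives upper bounds. The corresponding sieve on $B$ is known \cite{bsw22,oller}. It does not suffice, since a sparse set of curves could carry a positive proportion of all Selmer elements.

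The purpose of this paper is to prove the conjecture in all types. Let $c$ be the volume of $\Gamma\backslash\{v\in V(\R)\colon\Delta(v)\neq0,\ \hgt(v)<1\}$, where $V(\Z)$ has covolume one. Let $\mu_p$ be the measure of the set of $v\in V(\Z_p)$ with $p^2\mid\Delta(v)$.

\begin{theorem}\label{main}
In every type, and for every $M\ge2$,
\begin{equation}\label{maineq}
\lim_{X\to\infty}\frac{N(\cW_M,X)}{X^d}=c\Big(1-\prod_{p>M}(1-\mu_p)\Big)=O\Big(\frac1{M\log M}\Big).
\end{equation}
\end{theorem}

\begin{corollary}\label{selmer}
When the points $b$ are ordered by height, the average of $|\Sel_2J_b|$ exists and equals $3\cdot2^{m-1}$.
\end{corollary}

Our local analysis has a parallel in an argument of Guo, Wang and Wang \cite{gww} on the generalized spectra of graphs. Suppose that a rational orthogonal matrix with $p$ in its denominator carries one adjacency matrix $A$ to another. Using the primary decomposition of a totally isotropic subspace, they isolate a multiple factor $\phi$ of the characteristic polynomial modulo $p$ and arrive at two alternatives. Either the kernel of $\phi(A)$ modulo $p$ is larger than it has to be, or $\phi(A)$ has a kernel vector modulo $p^2$.

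There are two similar ways in which $p^2$ can divide $\Delta(v)$. An enlarged kernel of $\ad v$ modulo $p$ is a condition of codimension two, to which the geometric sieve applies. A coincidence modulo $p^2$ is the obstacle. Bhargava \cite{sieve} overcame it in several representations by converting the second alternative into the first with an element of $G(\Q)$. That is not possible here (Example 1). Instead we rescale the primary component belonging to the multiple factor, which gives local orbits of the first kind with the same invariants. A reciprocity law then shows that these come from global orbits, and that there are enough of them to dominate the orbits we wish to count. This step is modelled on Hecke's theorem that the different of a number field is a square in the class group \cite[Theorem 176]{hecke}. It uses quadratic forms on Galois cohomology in the manner of \cite{pr,kmr}.

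\section{Preliminaries}
Implied constants depend on the Dynkin diagram and on any parameters shown as subscripts.

\subsection{Rational and integral orbits}
A point $v$ of $V$ over a field is \emph{regular} if $\ad v$ has the largest possible rank, $\dim\hh-r$, and \emph{irregular} otherwise. Let $V^{\rm reg}$ be the regular locus. Let $b\mapsto\kappa_b$ be the Kostant section fixed in \cite{laga}, and let $Z_b$ be the stabilizer of $\kappa_b$ in $G$. The following facts are standard; see \cite{kr,thorne13} and \cite[\S\S2--3]{laga}.

\begin{lemma}\label{vinberg}
Let $k$ be a field of characteristic zero, and let $b\in B(k)$ with $\Delta(b)\ne0$.

(i) The group $G$ is split and semisimple. The map $\chi\colon V\to B$ is flat, it is smooth on $V^{\rm reg}$, and the regular points are dense in every fibre. The action map $G\times V^{\rm reg}\to V^{\rm reg}\times_BV^{\rm reg}$ is \'etale, and it is finite and surjective over the locus $\Delta\neq0$.

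(ii) The centralizer in $\hh$ of a point $v\in V_b(\bar k)$ is a Cartan subalgebra contained in $V$, called a Cartan subspace. All Cartan subspaces are $G(\bar k)$-conjugate and have finite normalizer in $G$. The stabilizer of $v$ is generated by the elements $\alpha^\vee(-1)$, $\alpha\in\Phi$. It is thereby identified with the quotient of $\Lambda/2\Lambda$ by the radical of its bilinear form, where $\Lambda$ is the coroot lattice.

(iii) For $v=g\kappa_b\in V_b(k)$ with $g\in G(\bar k)$, let $[v]\in H^1(k,Z_b)$ be the class of $\sigma\mapsto g^{-1}\sigma(g)$. Then $v\mapsto[v]$ is a bijection from $G(k)\backslash V_b(k)$ onto the kernel of $H^1(k,Z_b)\to H^1(k,G)$. At most four of these orbits meet a Kostant section.
\end{lemma}

We call the elements of this kernel \emph{orbit classes}. A split semisimple group over $\Q$ satisfies the Hasse principle for $H^1$ \cite{sansuc}. Hence a class in $H^1(\Q,Z_b)$ that is an orbit class at every place is an orbit class over $\Q$.

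\begin{lemma}[{\cite[Theorem 1.1 and \S7]{laga}}]\label{kummer}
(i) For $k$ and $b$ as above, $Z_b\cong J_b[2]$, and the image $\cK_b(k)$ of $J_b(k)/2J_b(k)$ in $H^1(k,Z_b)$ consists of orbit classes.

(ii) Let $p$ be sufficiently large, and let $b\in B(\Z_p)$ with $\ord_p\Delta(b)\le1$. The classes of the points of $V_b(\Z_p)$ are exactly the elements of $\cK_b(\Q_p)$. If $g\in G(\Q_p)$ and $v,gv\in V_b(\Z_p)$, then $g\in G(\Z_p)$.
\end{lemma}

The last assertion is the counterpart of a result of Wang and Yu \cite{wy}: a simple odd prime factor of the discriminant of an integral symmetric matrix cannot occur in the denominator of a rational orthogonal matrix that conjugates it to another integral matrix.

The group $\Sel_2J_b$ consists of the classes in $H^1(\Q,Z_b)$ that lie in $\cK_b(\Q_\nu)$ at every place $\nu$. By local duality and the local Euler characteristic formula \cite[Chapter I]{milne},
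\begin{equation}\label{half}
|\cK_b(\Q_\nu)|^2=|H^1(\Q_\nu,Z_b)|=O(1).
\end{equation}
For $b\in B(\Q)$, the group $\cK_b(\Q_p)$ is the unramified subgroup for almost all $p$.

Fix a split Cartan subalgebra $\ft\subset\hh$, with Weyl group $W$. Let $\nabla f_i\colon\hh\to\hh$ be the gradient of $f_i$ with respect to the Killing form. This map is $H$-equivariant, and $\nabla f_i(v)$ commutes with $v$. It therefore preserves $\ft$ and, by Lemma \ref{vinberg} (ii) and density, also $V$. We have the classical Jacobian formula
\begin{equation}\label{jac}
\det\big(\nabla f_1(t),\ldots,\nabla f_r(t)\big)=\text{const}\cdot\prod_{\beta>0}\beta(t),\qquad t\in\ft,
\end{equation}
with a nonzero constant.

We now fix $P_0>|\Phi|+1$ so large that the following hold for all primes $p>P_0$.
\begin{itemize}
\item Lemma \ref{kummer} (ii) applies, $G$ is reductive over $\Z_p$, and the smoothness and \'etaleness in Lemma \ref{vinberg} (i) hold over $\Z_p$.
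\item The map $\ft\to B$ is finite over $\Z_p$, and the $\nabla f_i$ have coefficients in $\Z_p$. The constants in \eqref{jac} and in the definition of $\Delta$ are $p$-adic units.
\item The elements of a fixed set $\mathcal{R}$ of representatives for the finite set $G(\widehat\Z)\backslash G(\mathbb{A}_f)/G(\Q)$ have trivial component at $p$.
\end{itemize}

\begin{lemma}\label{local}
Let $p$ be a prime, and let $v\in V(\Q_p)$ with $\chi(v)\in B(\Z_p)$ and $\Delta(v)\ne0$.

(i) The orbit $G(\Q_p)v$ meets $p^{-e_p}V(\Z_p)$, where $e_p$ does not depend on $v$.

(ii) If $v\in V(\Z_p)$ and $\ord_p\Delta(v)\le K$, there are $O_{p,K}(1)$ cosets $G(\Z_p)g$ in $G(\Q_p)$ with $gv\in V(\Z_p)$.

(iii) If $p>P_0$, there are $O(1)$ cosets $G(\Z_p)g$ such that $gv$ is integral and regular modulo $p$.
\end{lemma}
\begin{proof}
A finite group scheme over $\Q_p$ has finite $H^1$. So by Lemma \ref{vinberg} (ii), the Cartan subspaces over $\Q_p$ form finitely many $G(\Q_p)$-classes. On each of finitely many representatives the map $\chi$ is finite, and hence the preimage of $B(\Z_p)$ is compact. This gives (i).

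The set of $v\in V(\Z_p)$ with $\ord_p\Delta(v)\le K$ is compact. Since the action map is finite over $\Delta\neq0$, the elements $g$ that carry some point of this set into the set form a compact subset of $G(\Q_p)$. This gives (ii).

For (iii), let $b=\chi(v)$. The regular part of the reduction of $V_b$ has dimension $\dim G$ and bounded degree, so it has $O(p^{\dim G})$ points over $\F_p$. Their stabilizers have bounded order, and $|G(\F_p)|\gg p^{\dim G}$. These points therefore form $O(1)$ orbits under $G(\F_p)$. The action map is \'etale, so by Hensel's lemma two points of $V_b(\Z_p)$ with conjugate regular reductions are $G(\Z_p)$-conjugate. Each $G(\Z_p)$-orbit accounts for at most $|Z_b|$ cosets.
\end{proof}

\subsection{A quadratic map on Galois cohomology}
The central extension in the next lemma is familiar from real groups \cite{abptv}. It was used in the present setting in \cite{thorne16}.

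\begin{lemma}\label{ext}
There is a central extension $1\to\mathbb{G}_m\to\widehat G\to G\to1$ over $\Q$ whose commutator pairing on $Z_b$ is perfect whenever $\Delta(b)\neq0$.
\end{lemma}
\begin{proof}
Let $\widetilde G\to G$ be the simply connected cover and $F$ its kernel. By Lemma \ref{vinberg} (ii), it is enough to compute commutators for one Cartan subspace over $\mathbb{C}$. Choose a Chevalley basis for it with $\theta e_\alpha=-e_{-\alpha}$. Then $u_\alpha=e_\alpha-e_{-\alpha}$ lies in the Lie algebra of $G$, and $\tilde m_\alpha=\exp(\pi u_\alpha)\in\widetilde G(\mathbb{C})$ lifts $\alpha^\vee(-1)$. Put $\varepsilon_\alpha=\tilde m_\alpha^2\in F$.

Conjugation by $\tilde m_\beta$ multiplies $u_\alpha$ by $(-1)^{\langle\alpha,\beta^\vee\rangle}$. Hence $[\tilde m_\beta,\tilde m_\alpha]=1$ if $\langle\alpha,\beta^\vee\rangle$ is even. If it is odd, then $[\tilde m_\beta,\tilde m_\alpha]=\varepsilon_\alpha^{-1}$, and $\varepsilon_\alpha=\varepsilon_\alpha^{-1}$ because $\varepsilon_\alpha$ is central. Exchanging $\alpha$ and $\beta$ gives $\varepsilon_\alpha=\varepsilon_\beta$ in this case. The diagram is connected and $r\geq 2$, so all simple roots give the same element $\varepsilon$, and $\varepsilon^2=1$.

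The loop $\exp(su_\alpha)$, $0\le s\le2\pi$, is not contractible in the split real group: it lifts to an open path in the nonlinear double cover of the simply connected split group \cite{abptv}. The groups $H(\R)^\circ$ and $G(\mathbb{C})$ have a common maximal compact subgroup containing this loop, so $\varepsilon\neq1$.

Since $G$ is split, there is a character $\omega\colon F\to\mathbb{G}_m$ over $\Q$ with $\omega(\varepsilon)=-1$. Let $\widehat G$ be the pushout of $\widetilde G$ along $\omega$. Its commutator pairing on the stabilizer is induced by $(-1)^{\langle\,,\,\rangle}$ on $\Lambda/2\Lambda$, and it is perfect by Lemma \ref{vinberg} (ii).
\end{proof}

Let $q\colon H^1(k,Z_b)\to H^1(k,G)\to{\rm Br}(k)$ be the composite with the connecting map of this extension. It vanishes on orbit classes. It is also the connecting map of the extension restricted to $Z_b$, so Zarhin's formula \cite[\S2]{pr} gives
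\begin{equation}\label{polar}
q(x+y)=q(x)+q(y)+x\cup y.
\end{equation}
The cup product is taken with respect to the commutator pairing. It is killed by $2$, so no sign is needed. For $k=\Q_\nu$ we write $q_\nu$ and $\langle\,,\,\rangle_\nu$ for the local invariants, in $\Q/\Z$, of $q$ and of the cup product. By local duality, $\langle\,,\,\rangle_\nu$ is perfect.

\subsection{Counting orbits}
We quote two counting results.

\begin{lemma}[{\cite[\S8]{laga}}]\label{count}
The volume $c$ is finite, and $N(V(\Z),X)=(c+o(1))X^d$. For each bounded $\Omega\subset V(\R)$, the number of reducible points of $V(\Z)\cap X\Omega$ is $o(X^d)$.
\end{lemma}

\begin{remark}
In \cite{laga} the real points with $\Delta\ne0$ are covered by finitely many pieces, which are counted by the same argument. The final sum there is over the pieces that are soluble over $\R$, that is, have class in $\cK_b(\R)$. Lemma \ref{count} is the sum over all pieces. The orbits constructed in Section 3 are soluble over $\R$, so our proof can also be run on the soluble pieces alone. Only that case is needed for Corollary \ref{selmer}.
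\end{remark}

\begin{lemma}[{a consequence of \cite[Theorem 1.2]{oller}; see \cite{bsw22} for type $A$}]\label{base}
The number of $b\in B(\Z)$ with $\hgt(b)<X$ and $\Delta(b)\neq0$ such that $p^2\mid\Delta(b)$ for some prime $p>X^{1/2}$ is $o(X^d)$.
\end{lemma}

\begin{definition}
Let $B_2\subset B$ be the image of the set of points of $\ft$ that lie on at least two distinct root hyperplanes. For $p>P_0$, a point $b\in B(\Z_p)$ is \emph{nodal at $p$} if its reduction does not lie in $B_2$. Let $Y\subset V$ be the union of $\chi^{-1}(B_2)$ and the irregular locus.
\end{definition}

The irregular locus lies over the hypersurface $\Delta=0$ and is nowhere dense in each fibre. Together with the flatness of $\chi$, this shows that $Y$ has codimension at least two. Near a point of $\ft$ lying on the single root hyperplane $\alpha=0$, the function $\alpha^2$ is a local coordinate on $B$, and $\Delta$ is a unit times $\alpha^2$. Hence the singular points of $\{\Delta=0\}\subset V$ lie in $Y$. Counting the lifts of smooth and of singular points modulo $p^2$ gives
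\begin{equation}\label{mu}
\mu_p=O(p^{-2}).
\end{equation}

Let $\cW_{P,U}$ be the set of $v\in V(\Z)$ such that $p^2\mid\Delta(v)$ for some prime $P<p\le U$. For $U\geq P_0$, let $\mathcal{Y}_U$ be the set of $v\in V(\Z)$ whose reduction lies in $Y(\F_p)$ for some prime $p>U$. Both sets are $\Gamma$-invariant.

\begin{lemma}\label{easy}
(i) If $E$ is $\Gamma$-invariant and is a union of residue classes of total density $\mu$ to a fixed modulus, then $N(E,X)=(c\mu+o(1))X^d$.

(ii) $\lim_{P\to\infty}\limsup_{X\to\infty}X^{-d}N(\cW_{P,X^{1/2}},X)=0$.

(iii) For each fixed $D\geq1$, we have $N(\mathcal{Y}_{X^{1/2}},DX)=o(X^d)$.
\end{lemma}
\begin{proof}
By Lemma \ref{vinberg} (i), $\Gamma$ acts properly discontinuously on the real points with $\Delta\ne0$. Since $G$ acts faithfully on $V$, the action is free outside a closed null set. Given $\epsilon>0$, choose a finite union $\Omega$ of disjoint closed cubes in the free part of $\{\Delta\neq0,\ \hgt<1\}$, with $\vol\Omega>c-\epsilon$ and with no two points $\Gamma$-equivalent.

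By Lemma \ref{count}, the set $X\Omega$ contains $(\vol\Omega+o(1))X^d$ irreducible integral points. They represent distinct orbits of weight one, so the remaining orbits have total weight at most $(\epsilon+o(1))X^d$. Thus, uniformly over all $\Gamma$-invariant $E$,
\begin{equation}\label{tight}
\big|N(E,X)-|E\cap X\Omega|\big|\le(\epsilon+o(1))X^d .
\end{equation}
It is therefore enough to count in $X\Omega$ and then let $\epsilon\to0$.

Assertion (i) is now clear. If $p^2\le X$, each residue class modulo $p^2$ has $O_\Omega((X/p^2)^d)$ points in $X\Omega$. By \eqref{mu}, $|\cW_{P,X^{1/2}}\cap X\Omega|=O_\Omega(X^d/P)$, which gives (ii). Finally, as $Y$ has codimension at least two, the geometric sieve \cite[Theorem 3.3]{sieve} gives
$$|\mathcal{Y}_U\cap X\Omega|=O_\Omega\big(X^d/(U\log U)+X^{d-1}\big).$$
We apply this and \eqref{tight} with $DX$ in place of $X$ and with $U=X^{1/2}$ to obtain (iii).
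\end{proof}

\section{Proof of Theorem \ref{main}}
In view of Lemma \ref{easy}, the task is to treat the primes $p>X^{1/2}$. We first work at a single prime.

\begin{lemma}\label{rescale}
Let $p>P_0$, and let $b\in B(\Z_p)$ be nodal at $p$ with $2\le\ord_p\Delta(b)<\infty$. There are a point $b_0\in B(\Z_p)$ with $\ord_p\Delta(b_0)\le1$ and a $G$-equivariant polynomial map $\Psi\colon V\to V$ over $\Z_p$ with the following properties.

(i) If $w\in V_{b_0}(\overline{\Q}_p)$, then $\Psi(w)\in V_b(\overline{\Q}_p)$, and $w$ and $\Psi(w)$ have the same stabilizer in $G$.

(ii) If $w\in V_{b_0}(\Z_p)$, then $\Psi(w)$ is irregular modulo $p$.
\end{lemma}
\begin{proof}
Put $\ell=\ord_p\Delta(b)$ and $j=\lfloor\ell/2\rfloor\geq1$. Choose $t\in\ft(\overline{\Q}_p)$ with $\chi(t)=b$; it is integral. Since $b$ is nodal, there is exactly one pair of roots $\pm\alpha$ whose values at $t$ are not units, and $\ord_p\alpha(t)=\ell/2$.

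The characteristic polynomial of $\ad t$ is $x^r\prod_\beta(x-\beta(t))$. In its reduction, the factor $x$ has multiplicity $r+2$. The corresponding primary component is $\ft\oplus\hh_\alpha\oplus\hh_{-\alpha}=\ker\alpha\oplus\mathfrak{sl}_2$. We split $t$ accordingly:
$$t=z+y,\qquad y=\tfrac12\alpha(t)\alpha^\vee,\qquad\alpha(z)=0 .$$
For a unit $u\in\Z_p^\times$ put
$$y_0=up^{-j}y,\qquad t_0=z+y_0 .$$
Both $z$ and $y_0$ are integral. For $\beta\ne\pm\alpha$ the value $\beta(z)$ is a unit, so $\beta(t_0)$ is a unit for all but at most one residue class of $u$. As $p>|\Phi|+1$, we can choose $u$ so that all these values are units. Moreover
\begin{equation}\label{val}
\ord_p\alpha(t_0)=\ell/2-j\in\{0,\tfrac12\}.
\end{equation}

Let $\sigma\in{\rm Gal}(\overline{\Q}_p/\Q_p)$. Since $b$ is rational, $\sigma(t)=s_\sigma t$ for some $s_\sigma\in W$. Since $\sigma$ preserves valuations, $s_\sigma\alpha=\pm\alpha$. Thus $s_\sigma$ commutes with the projections onto $\ker\alpha$ and onto the line of $\alpha^\vee$, and so does $\sigma$. It follows that
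\begin{equation}\label{gal}
\sigma(z)=s_\sigma z,\qquad\sigma(y_0)=s_\sigma y_0,\qquad\sigma(t_0)=s_\sigma t_0 .
\end{equation}
Hence $b_0=\chi(t_0)$ lies in $B(\Z_p)$, and $\ord_p\Delta(b_0)=\ell-2j\le1$.

By \eqref{jac}, the vectors $\nabla f_i(t_0)$ form a basis of $\ft(\overline{\Q}_p)$. Write $z=\sum_ia_i\nabla f_i(t_0)$. Applying $\sigma$, and using \eqref{gal} and equivariance, we get $\sigma(a_i)=a_i$. So $a_i\in\Q_p$. On the other hand, Cramer's rule with \eqref{jac} and \eqref{val} gives $\ord_pa_i\ge-\frac12$. Therefore $a_i\in\Z_p$. The same argument applies to $y_0$. We obtain $\Z_p$-linear combinations $\Psi_1,\Psi_2$ of the $\nabla f_i$ with $\Psi_1(t_0)=z$ and $\Psi_2(t_0)=y_0$. Set
$$\Psi=\Psi_1+u^{-1}p^j\Psi_2,\qquad\text{so that}\quad\Psi(t_0)=t.$$

Every $w\in V_{b_0}(\overline{\Q}_p)$ has the form $ht_0$ with $h\in H(\overline{\Q}_p)$, and then $\Psi(w)=ht$. The regular semisimple elements $t$ and $t_0$ have the same centralizer in $H$, which proves (i). Also $\Psi_1(w)=hz$ is irregular, because $\alpha(z)=0$. If $w$ is integral, then $\Psi_1(w)$ is integral and the rank of $\ad\Psi_1(w)$ cannot increase on reduction. Since $\Psi(w)\equiv\Psi_1(w)\pmod p$, this proves (ii).
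\end{proof}

\begin{definition}
A coset $c_\nu+\cL_\nu$ of a subgroup $\cL_\nu\subset H^1(\Q_\nu,Z_b)$ is \emph{admissible} if it consists of orbit classes and $|\cL_\nu|^2=|H^1(\Q_\nu,Z_b)|$.
\end{definition}

By Lemma \ref{kummer} (i) and \eqref{half}, the subgroup $\cK_b(\Q_\nu)$ is admissible.

\begin{lemma}\label{coset}
For $p$ and $b$ as in Lemma \ref{rescale}, there is an admissible coset in $H^1(\Q_p,Z_b)$ each element of which is the class of a point of $V_b(\Z_p)$ that is irregular modulo $p$.
\end{lemma}
\begin{proof}
Write $\Psi(\kappa_{b_0})=g\kappa_b$ with $g\in G(\overline{\Q}_p)$, and let $c_p=[\Psi(\kappa_{b_0})]$. By Lemma \ref{rescale} (i), the map $x\mapsto g^{-1}xg$ is an isomorphism $\iota\colon Z_{b_0}\to Z_b$. It is defined over $\Q_p$, because $g^{-1}\sigma(g)$ lies in the abelian group $Z_b$. If $w=h\kappa_{b_0}\in V_{b_0}(\Q_p)$, then $\Psi(w)=hg\kappa_b$, and
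$$(hg)^{-1}\sigma(hg)=\iota\big(h^{-1}\sigma(h)\big)\cdot g^{-1}\sigma(g).$$
Thus $[\Psi(w)]=c_p+\iota[w]$. By Lemma \ref{kummer} (ii), as $w$ runs over $V_{b_0}(\Z_p)$ these classes fill the coset $c_p+\iota(\cK_{b_0}(\Q_p))$. It has the required size by \eqref{half}, and Lemma \ref{rescale} (ii) gives the irregularity.
\end{proof}

The next proposition shows that there is no global obstruction to prescribing admissible cosets.

\begin{proposition}\label{glue}
Let $b\in B(\Q)$ with $\Delta(b)\ne0$. For each place $\nu$, let $c_\nu+\cL_\nu$ be an admissible coset, equal to $\cK_b(\Q_\nu)$ for almost all $\nu$. Then the classes in $H^1(\Q,Z_b)$ that lie in $c_\nu+\cL_\nu$ for all $\nu$ form a nonempty set. This set is a coset of
$$\Sel_{\cL}=\{\xi\in H^1(\Q,Z_b)\colon\xi_\nu\in\cL_\nu\text{ for all }\nu\},$$
and it consists of orbit classes.
\end{proposition}
\begin{proof}
We may take $c_\nu=0$ for almost all $\nu$. The map $q_\nu$ vanishes on $c_\nu+\cL_\nu$, so \eqref{polar} gives
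\begin{equation}\label{linear}
q_\nu(x)=\langle c_\nu,x\rangle_\nu\qquad\text{for all }x\in\cL_\nu .
\end{equation}
In particular $q_\nu$ is additive on $\cL_\nu$. By \eqref{polar} again, $\cL_\nu$ is totally isotropic, and its size then forces $\cL_\nu^\perp=\cL_\nu$.

Let $\mathcal{H}$ be the restricted product of the groups $H^1(\Q_\nu,Z_b)$, with the pairing $\sum_\nu\langle\,,\,\rangle_\nu$. The compact open subgroup $\cL=\prod_\nu\cL_\nu$ is its own annihilator. By Poitou--Tate duality \cite[Theorem I.4.10]{milne}, so is the image $I$ of $H^1(\Q,Z_b)$. Hence the open subgroup $I+\cL$ is the annihilator of $I\cap\cL$.

An element of $I\cap\cL$ is the image of some $\xi\in\Sel_\cL$. By \eqref{linear} and the reciprocity law for the Brauer class $q(\xi)$,
$$\sum_\nu\langle c_\nu,\xi_\nu\rangle_\nu=\sum_\nu q_\nu(\xi_\nu)=0 .$$
Therefore $(c_\nu)_\nu\in I+\cL$, which says that our set is nonempty. It is clearly a coset of $\Sel_\cL$. Its elements are orbit classes at every place, and hence over $\Q$.
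\end{proof}

We now compare both kinds of integral orbits with the Selmer group. For $P\ge P_0$ and $b\in B(\Z)$ with $\Delta(b)\neq0$, let
$$\Sigma=\Sigma_P(b)=\{p>P\colon p^2\mid\Delta(b)\}.$$
We write $D\cdot b=(D^{d_i}b_i)_i$, so that $\chi(Dv)=D\cdot\chi(v)$.

\begin{proposition}\label{lower}
For each $P\geq P_0$ there is a positive integer $D$ with the following property. If $|\Sigma|\le s$ and $b$ is nodal at every $p\in\Sigma$, then $V_{D\cdot b}(\Z)$ contains $\gg_s|\Sel_2J_b|$ points that are pairwise not $G(\Q)$-conjugate and are irregular modulo every $p\in\Sigma$.
\end{proposition}
\begin{proof}
Apply Proposition \ref{glue} with the coset of Lemma \ref{coset} at each $p\in\Sigma$ and with $\cK_b(\Q_\nu)$ at all other places. This gives $|\Sel_\cL|$ distinct rational orbits in $V_b(\Q)$. The elements of $\Sel_2J_b$ that are trivial at the primes of $\Sigma$ lie in $\Sel_\cL$, so $|\Sel_\cL|\gg_s|\Sel_2J_b|$ by \eqref{half}.

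Let $v$ be a point of one of these orbits. We can choose $g_p\in G(\Q_p)$, equal to $1$ for almost all $p$, such that $g_pv$ is
\begin{itemize}
\item integral and irregular modulo $p$ if $p\in\Sigma$, by Lemma \ref{coset};
\item integral if $p>P$ and $p\notin\Sigma$, by Lemma \ref{kummer} (ii);
\item in $p^{-e_p}V(\Z_p)$ if $p\le P$, by Lemma \ref{local} (i).
\end{itemize}
Write $(g_p)_p=\gamma\rho g$ with $\gamma\in G(\widehat\Z)$, $\rho\in\mathcal{R}$ and $g\in G(\Q)$. Then $gv$ is $G(\Z_p)$-conjugate to $g_pv$ for all $p>P$. Its denominator divides an integer $D$ that depends only on $P$ and has no prime factor greater than $P$. The points $Dgv$ have the required properties.
\end{proof}

\begin{proposition}\label{upper}
Suppose that $|\Sigma|\le s$ and $\ord_p\Delta(b)\le K$ for all $p\le P$. Then the points of $V_b(\Z)$ that are regular modulo every $p\in\Sigma$ form $O_{P,K,s}(|\Sel_2J_b|)$ orbits under $\Gamma$.
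\end{proposition}
\begin{proof}
By Lemma \ref{kummer} (ii), the class of a point of $V_b(\Z)$ lies in $\cK_b(\Q_p)$ for every $p>P$ outside $\Sigma$. By \eqref{half}, the group of all classes with this property contains $\Sel_2J_b$ with index $O_{P,s}(1)$. So $O_{P,s}(|\Sel_2J_b|)$ rational orbits occur.

Fix one of them, and an integral point $v$ in it. For $g\in G(\Q)$, the coset $\Gamma g$ is determined by the cosets $G(\Z_p)g$. Suppose that $gv$ is integral, and regular modulo the primes of $\Sigma$. By Lemma \ref{local} (ii) and (iii), there are $O_{P,K}(1)$ choices for $G(\Z_p)g$ at each $p\le P$ and $O(1)$ choices at each $p\in\Sigma$. By Lemma \ref{kummer} (ii), there is one choice at every other prime. Hence the rational orbit contributes $O_{P,K,s}(1)$ orbits of $\Gamma$.
\end{proof}

\begin{proposition}\label{large}
We have $N(\cW_{X^{1/2}},X)=o(X^d)$.
\end{proposition}
\begin{proof}
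Fix $\epsilon>0$. Given $P\ge P_0$ and $K$, call $v\in V(\Z)$ \emph{typical} if
$$\ord_p\Delta(v)\le K\ \text{ for all }p\le P,\qquad v\notin\cW_{P,X^{1/2}},\qquad v\notin\mathcal{Y}_{X^{1/2}}.$$
The set $\{\Delta=0\}$ has measure zero in each $V(\Z_p)$. So by Lemma \ref{easy} we can choose first $P$ and then $K$ such that, for all large $X$, the orbits that are not typical contribute at most $\epsilon X^d$ to $N(V(\Z),X)$. From now on $P$, $K$ and the integer $D$ of Proposition \ref{lower} are fixed.

Let $\mathcal{T}$ be the set of typical points of $\cW_{X^{1/2}}$ of height less than $X$, and let $\mathcal{B}=\chi(\mathcal{T})$. For $b\in\mathcal{B}$, the set $\Sigma_P(b)$ is nonempty and consists of primes greater than $X^{1/2}$. Since $0<|\Delta(b)|\ll X^{|\Phi|}$, it has $O(1)$ elements. At each of these primes $b$ is nodal, and the points of $\mathcal{T}$ are regular. Proposition \ref{upper} gives
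$$N(\mathcal{T},X)\ll_{P,K}\sum_{b\in\mathcal{B}}|\Sel_2J_b| .$$

For each $b\in\mathcal{B}$, Proposition \ref{lower} supplies $\gg|\Sel_2J_b|$ orbits in $V_{D\cdot b}(\Z)$. They lie in $\mathcal{Y}_{X^{1/2}}$, have height less than $DX$, and have weight at least $1/|Z_b|$. At most four of them are reducible, by Lemma \ref{vinberg} (iii). Different points $b$ give different orbits. Therefore
$$\sum_{b\in\mathcal{B}}|\Sel_2J_b|\ll N(\mathcal{Y}_{X^{1/2}},DX)+|\mathcal{B}| .$$
Both terms on the right are $o(X^d)$, by Lemma \ref{easy} (iii) and Lemma \ref{base}. Hence
$$\limsup_{X\to\infty} X^{-d}N(\cW_{X^{1/2}},X)\le\epsilon,$$
and $\epsilon$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $M<P<X^{1/2}$ we have
$$\cW_{M,P}\subset\cW_M\subset\cW_{M,P}\cup\cW_{P,X^{1/2}}\cup\cW_{X^{1/2}} .$$
By Lemma \ref{easy} (i), $X^{-d}N(\cW_{M,P},X)$ tends to $c\big(1-\prod_{M<p\le P}(1-\mu_p)\big)$. Let $X\to\infty$ and then $P\to\infty$. Lemma \ref{easy} (ii) and Proposition \ref{large} give the first equality in \eqref{maineq}. The second follows from \eqref{mu}.
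\end{proof}

\begin{proof}[Proof of Corollary \ref{selmer}]
Laga \cite[\S9]{laga} proves that the uniformity estimate implies this statement. We recall where it enters. Selmer elements are counted by integral orbits with a weight $w=\prod_pw_p$, where $0\le w_p\le1$ and, for large $p$, $w_p(v)=1$ unless $p^2\mid\Delta(v)$. For large $M$ we therefore have
$$\prod_{p\le M}w_p-\mathbf{1}_{\cW_M}\le w\le\prod_{p\le M}w_p .$$
The truncated products are counted asymptotically in \cite{laga}, and the right-hand inequality yields Theorem \ref{old}. By Theorem \ref{main}, the left-hand inequality yields the same constant as a lower bound when $M\to\infty$.
\end{proof}

\section{Examples}
The first example illustrates Lemma \ref{rescale}. It also shows that the new orbits need not be rationally conjugate to the old ones, which is why Proposition \ref{glue} is needed.

\medskip
\noindent\textbf{Example 1} In type $A_2$, the space $V$ consists of the traceless $3\times3$ matrices that are self-adjoint for a split unimodular form. Let $p$ be large, and let $b$ correspond to the polynomial $f$ with roots $1+p$, $1-p$, $-2$. The multiple factor of $f$ modulo $p$ is $\phi(x)=x-1$, and $\det\phi(A)=3p^2$ for every $A\in V_b$. In the proof of Lemma \ref{rescale} we have $z=(1,1,-2)$ and $y=(p,-p,0)$, and we may take $t_0=(2,0,-2)$. On $V_{b_0}$,
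$$\Psi(w)=\big(I+\tfrac34w-\tfrac38w^2\big)+p\big(-I+\tfrac14w+\tfrac38w^2\big).$$
For integral $w$, the kernel of $\phi(\Psi(w))$ modulo $p$ has dimension two. For a point $A\in V_b(\Z_p)$ that is regular modulo $p$, the kernel of $\phi(A)$ has dimension one. These are the two alternatives of \cite{gww}.

The lattice $\Z_p^3$ is the orthogonal sum of the eigenlines of $w$. So the norm of an eigenvector of $\Psi(w)$ has even valuation. For the regular point $A$, the lattice is $\Z_p[x]/(f)$ with the form $(g,h)\mapsto{\rm Tr}(\eta gh/f'(x))$ for a unit $\eta$. Since $f'(1+p)=2p(p+3)$, the norm of an eigenvector for $1+p$ has odd valuation. Thus no element of $G(\Q_p)$ carries $A$ to $\Psi(w)$.

\medskip
\noindent\textbf{Example 2} The exceptional diagrams give the following families of non-hyperelliptic curves \cite[Table 1]{laga}, where each coefficient is indexed by its degree:
\begin{align*}
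E_6\colon\quad y^3&=x^4+(a_2x^2+a_5x+a_8)y+a_6x^2+a_9x+a_{12},\\
E_7\colon\quad y^3&=x^3y+a_{10}x^2+x(a_2y^2+a_8y+a_{14})+a_6y^2+a_{12}y+a_{18},\\
E_8\colon\quad y^3&=x^5+(a_2x^3+a_8x^2+a_{14}x+a_{20})y+a_{12}x^3+a_{18}x^2+a_{24}x+a_{30}.
\end{align*}
They are the plane quartics with a marked hyperflex, the plane quartics with a marked flex, and the trigonal curves of genus four with a marked triple ramification point. Types $A$ and $D$ give hyperelliptic curves with marked points. Table \ref{comp} compares the averages given by Theorem \ref{old} and by Corollary \ref{selmer}.

\begin{table}[htbp]
\centering
\footnotesize
\caption{\label{comp}The average size of $\Sel_2J_b$}
\begin{tabular}{ccccc}
\toprule
type & genus & $m$ & by Theorem \ref{old} & by Corollary \ref{selmer}\\
\midrule
$E_6$ & 3 & 1 & $\le3$ & $3$\\
$E_7$ & 3 & 2 & $\le6$ & $6$\\
$E_8$ & 4 & 1 & $\le3$ & $3$\\
$D_{2g+1}$ & $g\geq2$ & 2 & $\le6$ & $6$\\
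$D_{2g+2}$ & $g\geq1$ & 3 & $\le12$ & $12$\\
$A_{2g}$ & $g\geq1$ & 1 & $\le3$ & $3$\\
$A_{2g+1}$ & $g\geq1$ & 2 & $\le6$ & $6$\\
\bottomrule
\end{tabular}
\end{table}

The last example shows that the rate in Theorem \ref{main} cannot be improved.

\medskip
\noindent\textbf{Example 3} Let $p$ be large. The points of $\ft(\F_p)$ that lie on exactly one root hyperplane give $\gg p^{r-1}$ points of $B(\F_p)$ with $\Delta=0$ outside $B_2$. Over each of them, the orbit of the Kostant point contains $\gg p^{\dim G}$ regular points. Since $d=r+\dim G$, the hypersurface $\Delta=0$ in $V$ has $\gg p^{d-1}$ smooth points over $\F_p$. Each has $p^{d-1}$ lifts modulo $p^2$ on which $\Delta$ vanishes, so $\mu_p\gg p^{-2}$. The limit in \eqref{maineq} is therefore of exact order $1/(M\log M)$.

\end{document}
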